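\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\xo}{\xi_{\rm out}}

\title[Flexural-gravity water waves on $\R$]
{Bilinear estimates on long time intervals and large data global
regularity for flexural-gravity water waves}
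\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional irrotational Euler equations in infinite depth, with a free surface covered by a massless elastic sheet that obeys the Euler--Bernoulli law. We prove that this system is unconditionally globally well-posed for surface elevations in $H^{s+2}(\R)$ and potentials in $\dot H^{\frac12}\cap\dot H^{s+\frac12}(\R)$, for every $s\ge\frac32$. The data are not assumed to be small or localized, and there is no dissipation. The main step is to show that a solution with typical frequency $\La$ satisfies the bilinear estimates of free waves on time intervals of length $\La^{-3/4}$. It relies on a contraction in a Bourgain norm, and resembles a recursive argument introduced by Molinet and Tanaka for generalized KdV type equations. On each such interval, the relative change of a modified $H^s$ energy is $O(\La^{-3/4})$, which excludes blow-up.
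\end{abstract}
\maketitle

\section{Introduction}

We study an incompressible, inviscid and irrotational fluid that fills the domain $\{y<\eta(t,x)\}\subset\R^2$. It is subject to gravity and to the pressure $\p_x^4\eta$ exerted by an elastic sheet of negligible mass. Let $\Phi$ be the velocity potential, $\psi$ its trace on the surface, and $G(\eta)\psi=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$. After scaling out the physical constants, the equations read
\begin{equation}\label{eq1}
\begin{cases}
\p_t\eta=G(\eta)\psi,\\
\p_t\psi+\eta+\p_x^4\eta+\mathcal B(\eta,\psi)=0,
\end{cases}
\qquad
\mathcal B=\frac{\psi_x^2}2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}.
\end{equation}
This is the biharmonic model of flexural-gravity waves, which is used to describe waves beneath floating ice \cite{PV,TMPV}. By \cite{Z,CS} (see also \cite{L}), it has the form $\eta_t=\delta_\psi E$, $\psi_t=-\delta_\eta E$, where
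\begin{equation}\label{energy}
E(\eta,\psi)=\frac12\int_\R\big(\psi\,G(\eta)\psi+\eta^2+\eta_{xx}^2\big)\,dx .
\end{equation}
The energy bounds the slope of the surface. It gives no pointwise bound on the curvature or on the velocity. We address the question whether smooth solutions can break down in finite time.

\subsection{Previous Results on Well-Posedness}

For two-dimensional gravity or capillary waves, global solutions were constructed for small and spatially localized data in \cite{IP,AD,IT1}. For data of size $\epsilon\ll1$ without localization, modified energies give a lifespan of order $\epsilon^{-2}$ \cite{HIT,IT1}. Large gravity waves may form singularities \cite{CCFGG}. Ifrim and Tataru \cite{IT2} conjectured that one-dimensional dispersive flows with a defocusing cubic nonlinearity are global for small non-localized data, and they proved this for quasilinear Schr\"odinger equations.

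For a massless elastic sheet, the well-posedness results that we know of are local in time. They concern the geometrically nonlinear bending law of Plotnikov and Toland \cite{PT}; see Ambrose and Siegel \cite{AS} and, at low regularity, Wan and Yang \cite{WY}.

The closest results concern a sheet \emph{with inertia}, for which the pressure is $\p_t^2\eta+\p_x^4\eta$. Alazard, Kukavica and Tuffaha \cite{AKT} constructed global weak solutions of that system. Alazard, Shao and Yang \cite{ASY} proved that it is globally well-posed in the energy space. The inertia lowers the order of the nonlinearity and turns the system into an equation of Schr\"odinger type, for which there is a local theory at the level of the conserved energy. This mechanism is absent from \eqref{eq1}. Here the dispersion has order $\frac52$, the nonlinearity is that of the usual water wave system, and the natural multilinear estimates miss the energy space by $\frac18$ of a derivative. To our knowledge, global regularity for \eqref{eq1} was open, even for small data in a Sobolev space.

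\subsection{Main Results}

Put $\ell(\xi)=(1+\xi^4)^{\frac12}$ and $\om(\xi)=|\xi|^{\frac12}\ell(\xi)$. We identify $(\eta,\psi)$, where $\psi$ is defined modulo constants, with the complex function
\[
Z=\ell(D)\eta+i|D|^{\frac12}\psi .
\]
Thus $Z\in H^s$ means that $\eta\in H^{s+2}$ and $\psi\in\dot H^{\frac12}\cap\dot H^{s+\frac12}$. The energy space is $Z\in L^2$, and the linearized equation is $Z_t+i\om(D)Z=0$.

\begin{defn}
Let $s\ge\frac32$ and let $J$ be an interval. A function $Z\in C(J;H^s(\R))$ is a \emph{solution} of \eqref{eq1} if both equations hold in the sense of distributions, the second one modulo functions of $t$.
\end{defn}

\begin{thm}\label{theo1}
Let $s\ge\frac32$. For every $Z(0)\in H^s(\R)$, the system \eqref{eq1} has a solution $Z\in C(\R;H^s(\R))$, and this solution conserves $E$. On any interval $J\ni0$, it is the only solution in $C(J;H^{\frac32}(\R))$ with this initial datum. For every $t_1>0$, the solution map is locally Lipschitz from $H^s(\R)$ to $C([-t_1,t_1];H^s(\R))$.
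\end{thm}

\begin{cor}[Global regularity for arbitrarily large data]\label{cor1}
If $\eta(0)$ and $|D|^{\frac12}\psi(0)$ belong to $H^\infty(\R)$, then $\eta$ and $\psi_x$ are $C^\infty$ on $\R\times\R$.
\end{cor}

\begin{cor}[Growth bound for small energy]\label{cor2}
There is $E_0>0$ such that, for $s\ge\frac32$, every $H^s$ solution with $E\le E_0$ satisfies
$\|Z(t)\|_{H^s}\le C_se^{C_s|t|}(1+\|Z(0)\|_{H^s})$.
\end{cor}

\begin{rem}
The fluid equations in \eqref{eq1} are exact, and the bending law is linear, as in \cite{AKT,ASY}. The proof does not cover the law of \cite{PT} or periodic waves. We also do not prove well-posedness in the energy space.
\end{rem}

\subsection{Outline of The Proof}

The discussion in this subsection is heuristic. Consider a solution with $\|Z\|_{L^2}\les1$ and $\|Z\|_{H^s}\sim\La^s$. Suppose that it satisfies the bilinear estimates of free waves on intervals of length $T=\La^{-\gamma}$. After a normal form correction, the four-wave interactions change its $H^s$ energy by a proportion $\La^{-1}$ on each of these intervals. Summing over the intervals excludes blow-up if $\gamma<1$.

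The method of Koch and Tzvetkov \cite{KTz} chooses $T$ so that the Duhamel term is bounded by fixed-time estimates. The nonlinearity of \eqref{eq1} has size $\La^2$ in $L^2$, so this only gives $\gamma=2$.

Following Molinet and Tanaka \cite{MT}, we aim for longer intervals. In their argument, the Duhamel term is estimated by the very bilinear norm that one wants to control. A typical resonant term in \eqref{eq1} behaves like $\p_x(Z_NZ_{\rm low}^2)$, where $Z_N$ has frequency $N\gg1$. Thus $\beta=\|Z_NZ_{\rm low}\|_{L^2([0,T]\times\R)}$ satisfies
\[
\beta\les N^{-\frac34}\big(1+NT^{\frac12}\beta\big),
\]
and the last term is absorbed when $T\ll N^{-\frac12}$. This is the exponent found in \cite{MT} for a dispersion of order $\frac52$. Our solutions are rougher than those of \cite{MT}, and the quadratic terms also require the gain coming from their non-resonance. We therefore use a contraction in a Bourgain norm \cite{B}, which controls the bilinear norms and the modulations together. We fix $\gamma=\frac34$.

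Two further points are needed. First, as in \cite{MT}, we expand the nonlinearity in a power series and use only pointwise bounds on the symbols. Since the slope may be large, we expand $G(\eta)$ around a band-limited approximation of the surface at the hypothetical blow-up time. The analyticity of $G$ is classical (see, e.g., \cite{CSS}). What we need is a bound on its symbols, with a radius of convergence that does not depend on the approximation.

Second, four waves with almost equal velocities gain nothing from transversality, so the energy flux has to be small on such interactions. We deduce this from the Hamiltonian structure, without any smoothness of the symbols. Correction terms of the kind we use come from \cite{CKSTT}; see also \cite{HIT,MPV}. They were combined with short time estimates to obtain a priori bounds in \cite{KTa,CHT}. The iteration of local increments of a Sobolev norm follows \cite{S}.

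\subsection*{Plan of This Paper}
Section \ref{sec2} contains the notation and the linear and bilinear estimates. The Hamiltonian is expanded in Section \ref{sec3}. The estimates on intervals of length $\La^{-3/4}$ are proved in Section \ref{sec4}, and the a priori estimate in Section \ref{sec5}. Section \ref{sec6} treats the difference of two solutions and completes the proofs.

\section{Notation, Function Spaces and Basic Estimates}\label{sec2}

\subsection{Notation}
The Fourier transform is normalized by $f(x)=\int\hat f(\xi)e^{ix\xi}d\xi$. The space-time Fourier transform is $\tilde u$, and $u^\sharp$ is the function whose space-time Fourier transform is $|\tilde u|$. We fix an even $\chi\in C_c^\infty(\R)$, nonincreasing on $\R_+$ and equal to $1$ on $[-1,1]$. We put $U(t)=e^{-it\om(D)}$ and $\om_0(\xi)=|\xi|^{\frac52}$. Note that $\om-\om_0$ is bounded.

Let $\Gamma_d=\{\xi_1+\dots+\xi_d=0\}$. On $\Gamma_d$ we denote by $\mu_1\ge\dots\ge\mu_d$ the rearrangement of the $|\xi_j|$, and we set
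\[
M_j=\LR{\mu_j}=(1+\mu_j^2)^{\frac12},\qquad M_j=1\ \text{ if }j>d,\qquad N=M_1 .
\]
Then $N\le dM_2$. The \emph{$j$-th factor} of a multilinear form is the one that carries $\mu_j$. Each factor has a sign $\iota_j=\pm1$, and we write
\[
k_j=\iota_j\xi_j,\qquad \Omega=\sum_j\iota_j\om(\xi_j),\qquad \Omega_0=\sum_j\iota_j\om_0(\xi_j).
\]

In estimates for $d$-linear forms, the constants in $\les$ and $\sim$ and the thresholds in $\ll$ may depend on the Sobolev index and may grow polynomially in $d$. Such factors are $O(2^d)$, so they change the radius of convergence of a series only by an absolute factor. The letters $c,C$ denote positive absolute constants.

\subsection{Function Spaces}
We fix a sufficiently small absolute constant $\e>0$ and put $b=\frac12+\e$. An exponent $a\pm$ stands for $a\pm C\e$. For a function of sign $\iota$, we set
\[
\|u\|_{X^{\sigma,a}}=\|\LR{\xi}^\sigma\LR{\tau+\iota\om_0(\xi)}^a\tilde u\|_{L^2}.
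\]
The sign is $+$ unless stated otherwise, and $\bar u$ has the sign opposite to that of $u$. Replacing $\om_0$ by $\om$ gives an equivalent norm. We call $\LR{\tau+\iota\om_0(\xi)}$ the modulation, and $Q_{\ge L}$ is the projection to modulations $\ge L$.

Let $\cD F=\chi(t)\int_0^tU(t-t')F(t')dt'$ and $I=[0,T]$ with $T\le1$. We use the following standard estimates (see \cite{B} and \cite[\S2.6]{T}):
\begin{gather}
\|\chi(t)U(t)f\|_{X^{\sigma,a}}\le C\|f\|_{H^\sigma},\quad
\|\cD F\|_{X^{\sigma,a}}\le C\|F\|_{X^{\sigma,a-1}},\quad a\in\{b,1\},\label{duh}\\
\|\one_Iu\|_{X^{0,a}}\les T^{a'-a}\|u\|_{X^{0,a'}},\qquad 0\le a\le a'<\tfrac12,\label{cut}
\end{gather}
and the embedding $X^{\sigma,b}\subset C_b(\R;H^\sigma)$. Since $\LR{\xi}^{-3/4}\in L^2$, we also have
\begin{equation}\label{low}
\|\LR{D}^{-1}u^\sharp\|_{L^\infty_{t,x}}
+L^{\frac12}\|\LR{D}^{-1}(Q_{\ge L}u)^\sharp\|_{L^2_tL^\infty_x}\le C\|u\|_{X^{-\frac14,b}} .
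\end{equation}
For $\La\ge1$, the resolution space is defined by
\[
\|u\|_{Y^\sigma}=\|(1+|D|/\La)^\sigma u\|_{X^{0,b}}+\|u\|_{X^{-3,1}} .
\]

\subsection{Basic Estimates}
At a fixed time, Young's inequality gives
\begin{equation}\label{fixed}
\int_{\Gamma_d}\prod_{j\ge3}M_j^{-1}\prod_{j=1}^d|\hat u_j(\xi_j)|
\les\max_{i\ne l}\|u_i\|_{L^2}\|u_l\|_{L^2}\prod_{j\ne i,l}C\|u_j\|_{H^{-\frac14}} .
\end{equation}

\begin{lem}\label{lem_str}
Let $(q,r)$ be one of $(4,\infty)$, $(6,6)$, $(8,4)$, $(4,4)$, $(6,3)$, and let $\vartheta=\frac1q+\frac1{2r}-\frac14$. If $u$ has frequencies $\LR\xi\sim M$, then
\[
\|(\one_Iu)^\sharp\|_{L^q_tL^r_x}\les T^{\vartheta-}M^{\frac1{4r}-\frac18+}\|u\|_{X^{0,1-b}} .
\]
The same bound holds without $\one_I$ and without the power of $T$.
\end{lem}

\begin{proof}
For $\frac2q+\frac1r=\frac12$ and $q\ge4$, the Strichartz estimate \cite[Theorem 2.1]{KPV} reads
$\||D|^{\frac1{2q}}e^{\pm it\om_0(D)}f\|_{L^q_tL^r_x}\les\|f\|_{L^2}$. We transfer it to $X^{0,b}$, using the Sobolev embedding instead if $M\sim1$, and interpolate with $X^{0,0}=L^2_{t,x}$. For the five pairs, this gives
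\[
\|u^\sharp\|_{L^q_tL^r_x}\les M^{\frac1{4r}-\frac18}\|u\|_{X^{0,(1-2\vartheta)b}} .
\]
If $\vartheta>0$, we conclude by \eqref{cut}. If $\vartheta=0$, we first lower $b$ to $1-b$, at the cost of $M^{0+}$, by interpolating with the Sobolev bound $\|u\|_{L^q_tL^r_x}\les M^{\frac12}\|u\|_{X^{0,2/5}}$.
\end{proof}

\begin{lem}\label{lem_bil}
Let $u_1$ and $u_2$ have frequencies $\sim N$ and $\les N$, and let $1\le\Delta\les N$. Let $B$ be the function whose Fourier transform is the convolution of $|\tilde u_1|$ and $|\tilde u_2|$, restricted to $|k_1-k_2|\ge\Delta$. Then
\[
\|B\|_{L^2_{t,x}}\les\Delta^{-\frac12}N^{-\frac14+}\|u_1\|_{X^{0,\frac12-2\e}}\|u_2\|_{X^{0,\frac12-2\e}} .
\]
\end{lem}

\begin{proof}
The derivative of $\xi_1\mapsto\iota_1\om_0(\xi_1)+\iota_2\om_0(\xi-\xi_1)$ is $\om_0'(k_1)-\om_0'(k_2)$. It changes sign at most once, and its modulus is $\gtrsim\Delta N^{\frac12}$ on the domain of integration. The Cauchy--Schwarz inequality and a change of variables give the estimate with $X^{0,b}$ norms and without loss. We then interpolate with the bound $\|B\|_{L^2}\le C\|u_1^\sharp\|_{L^4}\|u_2^\sharp\|_{L^4}\les\|u_1\|_{X^{0,2/5}}\|u_2\|_{X^{0,2/5}}$.
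\end{proof}

We call $|k_1-k_2|$ the \emph{gap} between the two factors.

\begin{lem}\label{lem_res}
There is an absolute constant $K_0$ with the following property. If $d=3$ or $\mu_3\ge K_0dM_4$, then $|\Omega_0|\ge c\mu_1^{3/2}\mu_3$, and the gap between the first two factors is at least $\mu_3/2$. If $\mu_3\ge K_0dM_4$, then also $|\Omega|\ge cN^{3/2}M_3$.
\end{lem}

\begin{proof}
Assume that $|\xi_j|=\mu_j$. Since $|\xi_1+\xi_2+\xi_3|\le\mu_3/K_0$, both $\xi_2$ and $\xi_3$ have the sign opposite to that of $\xi_1$, and $\mu_2+(1-K_0^{-1})\mu_3\le\mu_1\le3\mu_2$. This gives the bound on the gap, and
\[
|\Omega_0|\ge\mu_1^{\frac52}-\mu_2^{\frac52}-\sum_{j\ge3}\mu_j^{\frac52}
\ge\Big(\tfrac52(1-K_0^{-1})-1-K_0^{-1}\Big)\mu_2^{\frac32}\mu_3 .
\]
The last claim follows from $|\Omega-\Omega_0|\le Cd$.
\end{proof}

\begin{rem}\label{rem_proc}
All integrals $\int_I\int_{\Gamma_d}m\prod\hat u_j\,dt$ below are estimated in the same way. We split $\Gamma_d$ into regions and single out at most five \emph{main} factors, which we decompose dyadically. This costs a polynomial in $d$ and a power of $\log(2N)$. We attach $\one_I$ to some of the main factors. Only then do we pass to space-time Fourier variables and replace every function by its modulus.

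Each remaining factor comes with a weight $M_j^{-1}$. Unless stated otherwise, it is placed in $L^\infty_{t,x}$ by \eqref{low}. We write $\Pi$ for the product of these weights, and we omit the norms of the factors from the intermediate bounds. Since $\sum_j(\tau_j+\iota_j\om_0(\xi_j))=\Omega_0$, the largest modulation is $\gtrsim\LR{\Omega_0}$.
\end{rem}

\section{Expansion of the Hamiltonian}\label{sec3}

We shall use factors of three types: $z^+=z$, $z^-=\bar z$, and a fixed function $z^\circ$. Their signs are $+$, $-$ and $+$. A \emph{vertex} is a list $V=((a_j,\xi_j))_{j\le d}$ with $a_j\in\{+,-,\circ\}$ and $\xi\in\Gamma_d$. To a symmetric function $h$ on the vertices we associate
\[
\cP(z)=\sum_{d\ge3}\ \sum_{a\in\{+,-,\circ\}^d}\ \int_{\Gamma_d}h(V)\prod_{j=1}^d\hat z^{a_j}(\xi_j).
\]
We denote by $\cP_a(\xi)$ the functional derivative of $\cP$ with respect to $\hat z^a(\xi)$. Finally, we put
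\[
\mathfrak m_3=N^{-\frac32}\mu_3^{\frac12},\qquad
\mathfrak m_d=N^{-\frac32}M_3^{\frac12}\prod_{j\ge4}M_j^{-1}\quad(d\ge4).
\]
Note that $\mathfrak m_d\le\prod_{j\ge3}M_j^{-1}$.

\begin{prop}\label{prop_chart}
Let $Z_*\in L^2(\R)$. There is $A=A(Z_*)\ge1$ such that, for every $0<\e_*\le c/A$, one can find
\begin{itemize}
\item $Z_0\in H^\infty$ with $\|Z_0-Z_*\|_{L^2}\le\e_*/2$,
\item $z^\circ\in H^\infty$ with $\|z^\circ\|_{L^2}+\|\chi(t)z^\circ\|_{X^{0,b}}\le\e_*$,
\item a real affine map $f$ that is continuous from $L^2$ to every $H^\sigma$,
\item a constant $C_0$ and a symmetric function $h$ with
\begin{equation}\label{hbound}
|h(V)|\le C_0A^d\,\mathfrak m_d,
\end{equation}
\end{itemize}
for which the following holds. If $Z=Z_0+z\in C(J;H^{\frac32})$ and $\sup_J\|z\|_{H^{-1/4}}\le c/A$, then \eqref{eq1} is equivalent to
\begin{equation}\label{eq2}
\p_t\hat z^\pm(\xi)=\mp i\om(\xi)\big(\hat z^\pm(\xi)+\cP_\mp(-\xi)\big)+\hat f^\pm(\xi),
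\end{equation}
where $f^+=f(z)$ and $f^-=\overline{f(z)}$.
\end{prop}

\begin{proof}
\textbf{Step 1: an integral equation.}
For real $p$ with $\hat p\in L^1$, put $q[p](x,x')=\int_0^1p(rx+(1-r)x')\,dr$. Let $\cT[p]$ be the operator with kernel $\p_xq[p]$. A direct computation gives
\begin{equation}\label{Tp}
\begin{gathered}
\widehat{q[p]}(\alpha,\alpha')=\frac{\hat p(\alpha+\alpha')}{|\alpha+\alpha'|}\one_{\alpha\alpha'>0},\\
\widehat{\cT[p]u}(\xi)=2\pi\int\frac{i\xi}{|\xi_1|}\one_{0<\xi/\xi_1<1}\,\hat p(\xi_1)\hat u(\xi-\xi_1)\,d\xi_1 .
\end{gathered}
\end{equation}
Let $\eta\in H^2$ and $q=q[\eta_x]=\frac{\eta(x)-\eta(x')}{x-x'}$. Let $\cC(\eta)=\cC_1+i\cC_2$ be the operator with kernel $\frac{i\p_xq}{\pi(1+iq)}$, where $\cC_1$ and $\cC_2$ are real.

We use two facts about domains bounded by a Lipschitz graph \cite{V,K}. If $\psi_x\in L^2$, then the nontangential maximal function of $\nabla\Phi$ is in $L^2$. Moreover, $\pm\frac12+K^*$ is invertible on $L^2$, where $K^*$ is the adjoint double layer potential. The operator $\cC_2$ is conjugate to $\pm2K^*$ through multiplication by $\LR{\eta_x}$, so $1-\cC_2$ is invertible on $L^2$.

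The function $\Phi_x-i\Phi_y$ is holomorphic. On the surface, its product with $1+i\eta_x$ is $v=\psi_x-iG(\eta)\psi$. Cauchy's formula gives $iv=(\mathcal H+\cC)v$, where $\mathcal H$ is the Hilbert transform. Taking real parts, we obtain
\begin{equation}\label{DN}
G(\eta)-|D|=(1-\cC_2)^{-1}(\cC_1+\cC_2\mathcal H)\,\p_x .
\end{equation}

\textbf{Step 2: an algebra of multilinear operators.}
For $n\ge0$ and $\delta\ge0$, let $\cO^n_\delta$ be the space of operators $R=R(p_1,\dots,p_n)$ of the form
\begin{align*}
\widehat{Ru}(\xi)={}&\int m_0\,\prod_{j=1}^n\hat p_j(\xi_j)\,\hat u\Big(\xi-\sum_{j=1}^n\xi_j\Big)d\xi_1\cdots d\xi_n\\
&+\int m_1\,\prod_{j=1}^n\hat p_j(\xi_j)\,\hat u\Big(\xi-\sum_{j=0}^n\xi_j\Big)d\xi_0\cdots d\xi_n .
\end{align*}
Here the symbols depend on $\xi$ and on the integration variables. With $\Sigma=|\xi_1|+\dots+|\xi_n|$, they are required to satisfy
\begin{equation}\label{sym}
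|m_0|\le\beta_0\one_{|\xi|\le\Sigma},\qquad
|m_1|\le\beta(\xi_0)e^{-\delta\max(|\xi_0|,\,|\xi|-\Sigma)} .
\end{equation}
The norm $\|R\|_\delta$ is the infimum of $\beta_0+\|\beta\|_{L^1}+\delta\|\beta\|_{L^2}$. This is a Banach space, and $\|R\|_{L^2\to L^2}\le\|R\|_\delta\prod\|\hat p_j\|_{L^1}$. We adjoin the identity to $\cO^0_\delta$, with norm $1$.

For a function $g=g_0+g_1(x,x')$ with $g_0$ constant, put $\|g\|_\delta=|g_0|+\|\nu\|_{L^1}+\delta\|\nu\|_{L^2}$, where
\[
\nu(\xi_0)=\int_{\alpha+\alpha'=\xi_0}|\hat g_1(\alpha,\alpha')|e^{\delta(|\alpha|+|\alpha'|)}d\alpha .
\]
For $\delta=0$, this is the norm of the Wiener algebra of $\R^2$ with a unit adjoined, and $\|q[p]\|_0=\|\hat p\|_{L^1}$. Let $g\cdot R$ be the operator whose kernel is that of $R$ multiplied by $g$. We record four properties.

(i) $\|RR'\|_\delta\le\|R\|_\delta\|R'\|_\delta$. Indeed, the variables $\xi_0$ and $\Sigma$ add under composition, the functions $\beta$ are convolved, and
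\[
\max(|\xi_0+\xi_0'|,|\xi|-\Sigma-\Sigma')\le\max(|\xi_0|,|\xi|-\Sigma)+|\xi_0'| .
\]
Complex conjugation and composition on the right with $\mathcal H$ preserve the norm.

(ii) $\|g\cdot R\|_\delta\le\|g\|_\delta\|R\|_\delta$, and $R\mapsto q[p_{n+1}]\cdot R$ maps $\cO^n_\delta$ to $\cO^{n+1}_\delta$ with norm at most $1$. Indeed, multiplying a kernel by $e^{i(\alpha x+\alpha'x')}$ shifts the output frequency by $\alpha$ and adds $\alpha+\alpha'$ to the difference between the output and input frequencies. For $q[p_{n+1}]$ we have $\alpha+\alpha'=\xi_{n+1}$ and $|\alpha|\le|\xi_{n+1}|$.

(iii) By \eqref{Tp}, $\cT\in\cO^1_\delta$ has norm at most $2\pi$. For fixed $p_0$, the operator $\cT[p_0]$ satisfies \eqref{sym} with $n=0$ and $\beta=2\pi|\hat p_0|e^{\delta|\xi_0|}$.

(iv) If $R\in\cO^0_{\delta_0}$ for some $\delta_0>0$, then $\|R\|_\delta\to\|R\|_0$ as $\delta\to0$. Indeed, if $\beta'$ and $\beta''$ are the least majorants for $0$ and $\delta_0$, then $(\beta')^{1-\delta/\delta_0}(\beta'')^{\delta/\delta_0}$ is a majorant for $\delta$. The same holds for functions $g$.

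\textbf{Step 3: expansion of $G$.}
Let $(\eta_*,\psi_*)$ correspond to $Z_*$, and put $q_*=q[\p_x\eta_*]$ and $\cC_*=\cC_2(\eta_*)$. By Wiener's lemma, there is $g=1+g_1$ with $\hat g_1\in C_c(\R^2)$ such that $\|1-g(1+iq_*)\|_0<\frac14$.

Let $\cS\subset\cO_0^0$ be the algebra of operators with a bounded and compactly supported symbol. By Wiener's lemma, (ii) and (iii), the map $\eta\mapsto\cC(\eta)$ is continuous from $H^2$ to the closure $\overline\cS$. Write $\cC_*=S+S'$ with $S\in\cS$ and $\|S'\|_0<1$, and put $R=(1-S')^{-1}\in1+\overline\cS$. Then
\[
(1-\cC_*)^{-1}=R+RSR+RS(1-\cC_*)^{-1}SR .
\]
By the Cauchy--Schwarz inequality, $S(1-\cC_*)^{-1}S\in\cS$. Hence the left-hand side belongs to $1+\overline\cS$, and there is $P\in1+\cS$ with $\|1-(1-\cC_*)P\|_0<\frac14$. Both $g$ and $P$ depend only on $\eta_*$.

Now choose $Z_0$, corresponding to $(\eta_0,\psi_0)$, with $\hat Z_0\in C_c$ and $\|Z_0-Z_*\|_{L^2}\le\e_*/2$. Put $p_0=\p_x\eta_0$ and
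\[
e_0=1-g(1+iq[p_0]),\qquad e_1=1-(1-\cC_2(\eta_0))P .
\]
We take $Z_0$ so close to $Z_*$ that, for $\delta=0$,
\begin{equation}\label{ineqs}
\begin{gathered}
\|e_0\|_\delta<\tfrac14,\quad\|e_1\|_\delta<\tfrac14,\quad\|g\|_\delta<2\|g\|_0,\quad\|P\|_\delta<2\|P\|_0,\\
\|\cT[p_0]\|_\delta<1+\|\cT[\p_x\eta_*]\|_0 .
\end{gathered}
\end{equation}
With $p=\p_x(\eta-\eta_0)$, the geometric series gives
\begin{equation}\label{Cser}
\cC(\eta)=\frac i\pi\sum_{k\ge0}g\,(e_0-ig\,q[p])^k\cdot(\cT[p_0]+\cT[p]).
\end{equation}
By (iv), the inequalities \eqref{ineqs} that do not involve $e_1$ hold for small $\delta>0$. Then \eqref{Cser} with $p=0$ shows that $e_1\in\cO_\delta^0$. Using (iv) again, we fix $\delta>0$ for which all of \eqref{ineqs} holds.

Give a series $\sum R_n$, with $R_n\in\cO^n_\delta$, the norm $\sum\rho^n\|R_n\|_\delta$. This norm is submultiplicative by (i). If $8\rho\|g\|_0\le1$, then \eqref{Cser} converges and $\cC(\eta)-\cC(\eta_0)$ has norm at most $C(\eta_*)\rho$. Since
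\[
(1-\cC_2(\eta))P=1-e_1-(\cC_2(\eta)-\cC_2(\eta_0))P,
\]
the Neumann series of the right-hand side converges for some $\rho>0$ \emph{that depends only on $\eta_*$}. By \eqref{DN},
\[
G(\eta)-|D|=\sum_{n\ge0}R_n(p,\dots,p)\,\p_x\quad\text{if }\|\hat p\|_{L^1}\le\rho,
\qquad\sum_n\rho^n\|R_n\|_\delta<\infty .
\]
Summing the majorants, we find a single pair $(\beta_0,\beta)$, with $\beta\in L^2$, such that every $\rho^nR_n$ satisfies \eqref{sym}.

\textbf{Step 4: the symbols of the Hamiltonian.}
Let $\cK=\frac12\int\psi(G(\eta)-|D|)\psi\,dx=\sum_n\cK_n$. The term $\cK_n$ is the integral of $\hat\psi(\zeta_1)\hat\psi(\zeta_2)\prod\hat p(\xi_j)$ against a measure, which we symmetrize in $\xi_1,\dots,\xi_n$. Since $G(\eta)$ is symmetric for all small $p$, this measure is symmetric in $\zeta_1,\zeta_2$. So are its singular part, which comes from $m_0$, and its absolutely continuous part, which comes from $m_1$.

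We may therefore apply \eqref{sym} with the larger of the $|\zeta_i|$ as the output frequency. Let $\zeta_-\le\zeta_+$ be the two numbers $|\zeta_i|$. The two densities are bounded by $C\rho^{-n}$ times
\[
\beta_0\,\zeta_-\one_{\zeta_+\le\Sigma}\qquad\text{and}\qquad
\zeta_-\,\beta(\xi_0)\,e^{-\frac\delta2|\xi_0|}e^{-\frac\delta2(\zeta_+-\Sigma)_+},
\]
where $\xi_0=-\zeta_1-\zeta_2-\sum_{j\ge1}\xi_j$. We define $\hat z^\circ$ as a small positive multiple of $|\xi|^{\frac12}|\hat\psi_0|+\beta e^{-\delta|\xi|/4}$, and we substitute
\[
p=\tfrac12\p_x\ell(D)^{-1}(z^++z^-),\qquad
|D|^{\frac12}\psi=|D|^{\frac12}\psi_0+\tfrac1{2i}(z^+-z^-).
\]
For $n\ge1$, this writes $\cK_n$ as a sum of forms with $d=n+2$ or $d=n+3$ factors, at most three of which are $z^\circ$. Note that $\zeta_-/\zeta_+\le\LR{\zeta_-}/\LR{\zeta_+}$. Up to a constant independent of $n$, the symbols are therefore bounded by
\[
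(C/\rho)^n\LR{\zeta_-}^{\frac32}\LR{\zeta_+}^{\frac12}e^{-\frac\delta2(\zeta_+-\Sigma)_+}\prod_{j=1}^dM_j^{-1}.
\]
Since $\mu_3\ge\min(\zeta_-,\Sigma/n)$, we have $\zeta_-\le n\mu_3+(\zeta_+-\Sigma)_+$. Together with $N\le dM_2$, this gives \eqref{hbound} for $d\ge4$, with $A=C/\rho$. If $d=3$, then $\mu_1=|\xi_1|\le2\zeta_+$ and $\mu_3=\zeta_-$. The symbol is then $\les(\mu_3/\mu_1)^{\frac12}\mu_1/\ell(\mu_1)\les\mathfrak m_3$.

Let $\cP=\pi^{-1}\sum_{n\ge1}\cK_n$, with symmetrized symbols. We have $\|\hat p\|_{L^1}\le C\|z\|_{H^{-1/4}}$. By \eqref{fixed}, the series and its derivative converge absolutely for $z\in L^2$ with $\|z\|_{H^{-1/4}}\le c/A$. Hamilton's equations read $Z_t=-i\om(D)(Z+2\delta_{\bar Z}\cK)$. This is \eqref{eq2} with
\[
f(z)=-i\om(D)Z_0+\ell(D)R_0\psi_x .
\]
By \eqref{sym} with $n=0$, this map is continuous from $L^2$ to every $H^\sigma$.
\end{proof}

From now on $\e_*=c_0/A$, where $c_0$ is an absolute constant so small that all the series in $d$ below converge geometrically. We call the resulting objects a \emph{chart at $Z_*$}. Implicit constants may depend on the chart and on the number $K$ introduced below. They never depend on $\La$.

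\section{Improved refined bilinear estimates}\label{sec4}

Throughout this section and the next one,
\[
T=\La^{-\frac34},\qquad I=[0,T].
\]
We write \eqref{eq2} as $z_t+i\om(D)z=F(z)+f(z)$. The main result of this section is the following.

\begin{prop}[Estimates on long intervals]\label{prop_long}
Let $\sigma\ge\frac12$ and $K\ge1$. There is $\La_*$, depending on $\sigma$, $K$ and the chart, with the following property. If $\La\ge\La_*$ and
\begin{equation}\label{data}
\|z(0)\|_{H^{-\frac14}}\le\e_*,\qquad\|(1+|D|/\La)^\sigma z(0)\|_{L^2}\le K,
\end{equation}
then the map
\[
z\mapsto\chi(t)U(t)z(0)+\cD\big(\one_I(F(z)+f(z))\big)
\]
is a contraction of ratio $\frac12$, for the $Y^\sigma$ norm, on the set
\begin{equation}\label{ball}
\|z\|_{X^{-\frac14,b}}\le C\e_*,\qquad\|z\|_{Y^\sigma}\le CK .
\end{equation}
In particular, \eqref{eq2} has a solution on $I$ with an extension that satisfies \eqref{ball}.
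\end{prop}

By Lemmas \ref{lem_str} and \ref{lem_bil}, this solution obeys on all of $I$ the linear and bilinear estimates of free waves, up to the small losses stated there. The next proposition is the main step of the contraction. It bounds the Duhamel term by means of those same estimates, with a small factor.

\begin{prop}\label{prop_multi}
Let $\sigma\ge\frac12$ and $d\ge3$. Let $F_d$ be a $(d-1)$-linear Fourier multiplier, with inputs of arbitrary signs. Regard its symbol $m$ as a function on $\Gamma_d$, where one variable $\xo$ is minus the output frequency. If $|m|\le\LR{\xo}^{\frac52}\mathfrak m_d$, then
\[
\|\cD(\one_IF_d(u_1,\dots,u_{d-1}))\|_{Y^\sigma}
\les\La^{-c}\max_{\#\mathcal J\le3}\ \prod_{j\in\mathcal J}\|u_j\|_{Y^\sigma}\prod_{j\notin\mathcal J}C\|u_j\|_{X^{-\frac14,b}} .
\]
\end{prop}

\begin{proof}
By \eqref{fixed} and duality, $F_d$ is bounded in $L^\infty_tH^{-3}$. By \eqref{duh}, this controls the $X^{-3,1}$ norm with a factor $T^{\frac12}$.

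For the other part of the norm, we use \eqref{duh} and pair $\one_IF_d$ with a function $v\in X^{0,1-b}$ of sign $-$. We call $v$ the dual factor, and we follow Remark \ref{rem_proc}. One of the first two factors is an input, and it absorbs the weight $(1+|\xo|/\La)^\sigma$.

\medskip\noindent
\textbf{Case 1:} $M_3\gtrsim N$, or $v$ is not among the first two factors.

Then $\LR{\xo}\les M_3$, and a second input has frequency $\gtrsim N$. This input provides a factor $(1+N/\La)^{-\frac12}$. It suffices to bound each dyadic piece by
\begin{equation}\label{goal1}
(N/T)^{0+}(TN^{\frac12})^\kappa=(N\La)^{0+}\La^{-\frac\kappa4}(N/\La)^{\frac\kappa2},\qquad\kappa\in\{\tfrac14,\tfrac12\},
\end{equation}
because the sum over $N$ is then $\les\La^{-\frac1{16}+}$. We use $|m|\le\LR{\xo}^{\frac52}\prod_{j\ge3}M_j^{-1}$.

Suppose first that $d\ge4$ and $\LR{\xo}\les M_4$. The main factors are $v$ and the three inputs of highest frequency. All four have frequency $\gtrsim\LR{\xo}$, and $|m|\les\LR{\xo}^{\frac12}\Pi$. We attach $\one_I$ to all four and place them in $L^4_{t,x}$. Lemma \ref{lem_str} gives $N^{0+}\LR{\xo}^{\frac14}T^{\frac12-}$, which is \eqref{goal1} with $\kappa=\frac12$.

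Otherwise $v$ is among the first three factors, and $d=3$ or $M_3\gg M_4$. These three are the main factors, and we attach $\one_I$ to each of them. We have $|m|\les M_3^{3/2}\Pi$. By Lemma \ref{lem_res}, the largest modulation is $\gtrsim M_3^{5/2}$. If it belongs to a main factor, we place that factor in $L^2_{t,x}$ and the other two in $L^4_{t,x}$. If it belongs to another factor, we place that factor in $L^2_tL^\infty_x$ by \eqref{low}, and the three main factors in $L^6_tL^3_x$. Either way we obtain
\[
N^{0+}M_3^{\frac32}M_3^{-\frac54}M_3^{-\frac18}T^{\frac14-},
\]
which is \eqref{goal1} with $\kappa=\frac14$.

\medskip\noindent
\textbf{Case 2:} $M_3\ll N$, and $v$ is among the first two factors.

Let $u$ be the other one of the first two factors, and let $u'$ be the third factor. We attach $\one_I$ to $v$ only. By \eqref{cut}, $\|\one_Iv\|_{X^{0,1/2-2\e}}\les T^\e\|v\|_{X^{0,1-b}}$. It suffices to bound each dyadic piece by $T^\e N^{-c}$.

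Suppose that $d\ge4$ and $M_3\les M_4$. With the first four factors as main factors, $|m|\les N\Pi$. We pair $v$ with $u'$, and $u$ with the fourth factor. Both gaps are $\gtrsim N$, so Lemma \ref{lem_bil} gives $T^\e N^{-\frac12+}$.

Otherwise $d=3$ or $M_3\gg M_4$. The main factors are then $v,u,u'$, and $|m|\les N\mu_3^{1/2}\Pi$. If $\mu_3\le N^{-\frac34}$, we place $\one_Iv$ in $L^2_{t,x}$ and apply Lemma \ref{lem_bil} to $u,u'$. This gives $T^\e N^{\frac58-\frac34+}$.

If $\mu_3>N^{-\frac34}$, we localize $\mu_3$ dyadically and put $L=N^{\frac32}\mu_3\ge N^{\frac34}$. Then $|m|\les N^{\frac14}L^{\frac12}\Pi$, and the largest modulation is $\gtrsim L$ by Lemma \ref{lem_res}. There are four possibilities for this modulation.
\begin{itemize}
\item It belongs to $\one_Iv$. We place this factor in $L^2_{t,x}$ and apply Lemma \ref{lem_bil} to $u,u'$. This gives $T^\e N^{\frac14-\frac34+}$.
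\item It belongs to $u$ or to a factor that is not main. By \eqref{low}, the product of $u$ with the weighted remaining factors is $\les L^{-\frac12}$ in $L^2_{t,x}$. Lemma \ref{lem_bil} applied to $\one_Iv,u'$ gives the same bound as before.
\item It belongs to $u'$, and $M_3\ge N^{\frac1{30}}$ with $M_3\gg1$. By Lemma \ref{lem_res}, the gap between $v$ and $u$ is $\gtrsim M_3$. We place $u'$ in $L^2_{t,x}$, and Lemma \ref{lem_bil} gives $T^\e N^{0+}M_3^{-1/2}\le T^\e N^{-\frac1{60}+}$.
\item It belongs to $u'$, and $M_3\les N^{\frac1{30}}$. We use
\[
\|Q_{\gtrsim L}u'\|_{L^2}\les L^{-1}M_3^3\|u'\|_{X^{-3,1}}
\]
and place $\one_Iv$ and $u$ in $L^4_{t,x}$. This gives $T^\e N^{\frac14}L^{-\frac12}M_3^3\les T^\e N^{-\frac1{40}}$.
\end{itemize}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_long}]
By \eqref{hbound}, $F$ is a sum over $d\ge3$ of at most $3^d$ operators, each of which is $CC_0dA^d$ times an operator as in Proposition \ref{prop_multi}. On $I$, their inputs are $z$, $\bar z$ and $\chi(t)z^\circ$. On the set \eqref{ball}, all but three inputs contribute a factor $C\e_*$, so the sum over $d$ converges. The term $f(z)$ contributes $O(T^{\frac12})$ by \eqref{duh}.

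Hence the Duhamel term is $O(\La^{-c})$ in $Y^\sigma$, and therefore also in $X^{-1/4,b}$. By multilinearity, its Lipschitz constant in $Y^\sigma$ is $O(\La^{-c})$ as well. The free term is estimated by \eqref{duh}. It remains to take $\La_*$ large.
\end{proof}

\section{A priori estimate}\label{sec5}

Let $s\ge\frac32$. For $n\ge1$ we put
\[
\varphi(\xi)=|\xi|^{2s+\frac52}\chi(\xi/n),\qquad
\mathcal Q_n(z)=\int\frac{\varphi}{\om}|\hat z|^2d\xi,\qquad
W=\sum_j\iota_j\varphi(\xi_j).
\]
The truncation only serves to justify the computations. The estimates use only that $\varphi$ is even and that $|\varphi|+\LR\xi|\varphi'|\les\LR\xi^{2s+\frac52}$, so they are uniform in $n$.

\begin{prop}\label{prop_apri}
There are functionals $\mathcal E_n$, depending only on $n$, $s$ and the chart, with the following property. Under the hypotheses of Proposition \ref{prop_long} with $\sigma=s$,
\begin{equation}\label{apri}
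\begin{gathered}
|\mathcal E_n(z(0))-\mathcal Q_n(z(0))|\les\La^{2s-\frac14},\\
|\mathcal E_n(z(T))-\mathcal E_n(z(0))|\les T\La^{2s}.
\end{gathered}
\end{equation}
\end{prop}

The flux of $\mathcal E_n$ will be controlled by the next lemma. On $\Gamma_d$ we set
\[
\Theta=N^{-\frac52}|\Omega|+N^{-2s-\frac52}|W|+M_5/N .
\]

\begin{lem}\label{lem_flux}
Let $d\ge4$, and let $m$ be a symbol on $\Gamma_d$ such that
\begin{equation}\label{fluxsym}
|m|\le N^{2s}M_4^{\frac12}\min\big\{1,(N/M_4)^{\frac52}\Theta\big\}\prod_{j\ge5}M_j^{-1}.
\end{equation}
Then
\[
\Big|\int_I\int_{\Gamma_d}m\prod_{j=1}^d\hat u_j\,dt\Big|
\les T\La^{2s}\max_{\#\mathcal J\le5}\ \prod_{j\in\mathcal J}\|u_j\|_{Y^s}\prod_{j\notin\mathcal J}C\|u_j\|_{X^{-\frac14,b}} .
\]
\end{lem}

\begin{proof}
We label the factors so that $|\xi_j|=\mu_j$. The first four are main factors, and we attach $\one_I$ to each of them. The first two provide a factor $(1+N/\La)^{-2s}$. It suffices to bound each dyadic piece by
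\begin{equation}\label{goal2}
(N/T)^{0+}N^{2s}\big(N^{-1}+N^{-\frac34}T^{\frac14}\big),
\end{equation}
because the sum over $N$ is then $\les\La^{2s-\frac{15}{16}+}\le T\La^{2s}$. We first prove \eqref{goal2} in three situations.

\medskip\noindent
(a) \emph{$|\Omega_0|\gtrsim N^{\frac52}$.} If the largest modulation belongs to a main factor, we place that factor in $L^2_{t,x}$ and the other three in $L^6_{t,x}$. If it belongs to another factor, we place that factor in $L^2_tL^\infty_x$ and the four main factors in $L^8_tL^4_x$. Either way we obtain
$(N/T)^{0+}N^{2s}M_4^{1/2}N^{-5/4}M_4^{-1/4}$, which is acceptable.

\medskip\noindent
(b) \emph{For some $1\ll\Delta\les N$, the main factors form two pairs with gaps $\gtrsim\Delta$, each pair contains a frequency $\sim N$, and $|m|\les N^{2s-\frac12}\Delta\,\Pi$.} Two applications of Lemma \ref{lem_bil} give $N^{2s-1+}$.

\medskip\noindent
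(c) \emph{$M_4\sim N$ and $|m|\les N^{2s-\frac12}\prod_{j\ge6}M_j^{-1}$.} If $d=4$, we place all the factors in $L^4_{t,x}$. If $d\ge5$, the fifth factor is also main. We place it in $L^4_tL^\infty_x$, two of the first four in $L^4_{t,x}$, and the other two in $L^8_tL^4_x$. In both cases we obtain at most $N^{2s-\frac12-\frac14+}T^{\frac14-}$.

\medskip
It remains to check that these situations cover $\Gamma_d$. If $M_3\ll N$, then (b) applies with $\Delta=N$ and the pairs $(1,3)$ and $(2,4)$. If $M_4\ll M_3\sim N$, then (a) applies by Lemma \ref{lem_res}. If $M_5\sim N$, then (c) applies.

We may thus assume that $M_5\ll M_4\sim N$. Let $k_{(1)}\le\dots\le k_{(4)}$ be the rearrangement of $k_1,\dots,k_4$, and put
\[
\Delta_0=k_{(4)}-k_{(1)},\qquad\Delta_1=\min\{k_{(3)}-k_{(1)},\,k_{(4)}-k_{(2)}\}.
\]
The main factors form two pairs with gaps at least $\Delta_1$, and three of the $k_j$ lie in an interval of length $\Delta_1$. Moreover,
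\begin{equation}\label{mom}
\Big|\sum_{j\le4}\iota_jk_j\Big|\le dM_5 .
\end{equation}

Suppose that $\sum_{j\le4}\iota_j=0$. Since $\om_0$ and $\varphi$ are even, the mean value theorem gives $\Theta\les(\Delta_0+M_5)/N$. If $\Delta_0\les M_5$, then (c) applies. If $\Delta_0\gg M_5$, then $\Delta_1\ge\Delta_0/4$, because the left-hand side of \eqref{mom} is at least $\Delta_0-2\Delta_1$. Then (b) applies after a dyadic decomposition $\Delta_0\sim\Delta$.

Suppose that $\sum_{j\le4}\iota_j\ne0$. If $\Delta_1\gtrsim N$, then (b) applies with $\Delta=N$. Otherwise three of the $k_j$ are within a distance $\ll N$ of a number $k$ with $|k|\sim N$. Let $e\in\{\pm1,\pm3\}$ be the sum of their signs, and let $\iota$ be the remaining sign. By \eqref{mom}, the remaining frequency has modulus $|ek|$ up to an error $\ll N$. Hence
\[
\big|\Omega_0-(e+\iota|e|^{\frac52})|k|^{\frac52}\big|\ll N^{\frac52}.
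\]
The coefficient $e+\iota|e|^{\frac52}$ vanishes only if $e=-\iota$, which is excluded. So (a) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_apri}]
\textbf{Step 1: the modified energy.}
We call a vertex \emph{non-resonant} if
\begin{itemize}
\item[(N1)] $\mu_3\ge K_0dM_4$, or
\item[(N2)] $\mu_2\ge K_0dM_3$ and the first two factors have the same sign.
\end{itemize}
Under (N2) we have $|\Omega|\gtrsim N^{\frac52}$ and $|W|\les N^{2s+\frac52}$. If (N2) fails, then either $M_3\gtrsim N$ or the first two signs are opposite. Since $\mu_1-\mu_2\le d\mu_3$, this gives
\begin{equation}\label{W}
|W|\les N^{2s+\frac32}M_3\qquad\text{if (N2) fails.}
\end{equation}
Put $r=W/\Omega$ on the non-resonant vertices, and $r=0$ on the others. By \eqref{W} and Lemma \ref{lem_res}, $|r|\les N^{2s}$.

Let $\cP[r]$ be the series $\cP$ with $h$ replaced by $hr$, and define
\[
\mathcal E_n=\mathcal Q_n+\cP[r].
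\]
Since $|r|\mathfrak m_d\les N^{2s-\frac14}M_3^{-3/4}\prod_{j\ge4}M_j^{-1}$, Young's inequality gives $|\cP[r]|\les1+\|z\|_{H^{s-1/8}}^2$. This proves the first bound in \eqref{apri}.

\textbf{Step 2: the time derivative.}
We write $\p_tz^\circ=0=-i\om(D)z^\circ+f^\circ$, with $f^\circ=i\om(D)z^\circ\in H^\infty$. For fixed $n$, the weight $\varphi$ has compact support and $r=O(N^{-\frac32})$. As $z\in C(I;H^{\frac32})$, the integrals below converge absolutely. By \eqref{eq2},
\begin{align*}
\frac d{dt}\mathcal Q_n&=i\cP[W]-i\int\varphi\,\hat z^\circ\cP_\circ\,d\xi+2\operatorname{Re}\int\frac\varphi\om\hat f\,\overline{\hat z}\,d\xi,\\
\frac d{dt}\cP[r]&=-i\cP[r\Omega]-i\mathcal R+\sum_{a}\int\cP[r]_a\,\hat f^a\,d\xi,
\end{align*}
where
\[
\mathcal R=\int\om(\lambda)\big(\cP[r]_+(\lambda)\,\cP_-(-\lambda)-\cP_+(\lambda)\,\cP[r]_-(-\lambda)\big)\,d\lambda .
\]
The terms that contain $\varphi\hat z^\circ$, $f$ or $f^a$ are $O(\La^{2s})$ at each time, by \eqref{fixed} and \eqref{ball}. It remains to estimate the integrals over $I$ of $\cP[W-r\Omega]$ and of $\mathcal R$. We omit the factors $C_0A^d$, which are summed as in Section \ref{sec4}.

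\textbf{Step 3: the terms with one vertex.}
The symbol of $\cP[W-r\Omega]$ is $hW$, restricted to the vertices where (N1) and (N2) both fail. There $M_3\les M_4$, and \eqref{W} holds. If $d=3$, then $|hW|\les N^{2s}M_3^{-1}$, so this term is $O(\La^{2s})$ at each time by \eqref{fixed}. If $d\ge4$, then
\[
|h|\les N^{-\frac32}M_4^{-\frac12}\prod_{j\ge5}M_j^{-1},\qquad
|W|\les N^{2s+\frac32}\min\{M_4,N\Theta\}.
\]
Thus $hW$ satisfies \eqref{fluxsym} up to a constant, and Lemma \ref{lem_flux} applies.

\textbf{Step 4: the terms with two vertices.}
The expression $\mathcal R$ is a sum over pairs of vertices $V',V''$, of degrees $d',d''$, where $V'$ contains the entry $(+,\lambda)$ and $V''$ contains $(-,-\lambda)$. Each pair gives a form in the $d=d'+d''-2\ge4$ other entries, which we call external. Its symbol is
\[
m=d'd''\,\om(\lambda)\,h(V')h(V'')\,(r'-r'').
\]
Primed quantities refer to $V'$ and $V''$, and unprimed ones to the external entries. The contributions of $\lambda$ cancel, so that
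\begin{equation}\label{add}
\Omega=\Omega'+\Omega'',\qquad W=W'+W''.
\end{equation}

We may assume that $M_3'\ge M_3''$, the other case being symmetric. Each vertex has two external frequencies of size at least $M_3''$, and so $M_3''\le M_4$. We also have $M_3'\les M_3$. This is clear if $V'$ has three external frequencies of size at least $M_3'$. Otherwise it has two, and $\LR\lambda\ge M_3'$, which forces an external frequency of $V''$ to be $\gtrsim M_3'$.

By \eqref{hbound}, $|h(V')|\les(M_1')^{\frac12}(M_3')^{\frac32}\prod_{j\ge1}(M_j')^{-1}$, and similarly for $V''$. Since $\LR\lambda,M_1',M_1''\les N$, we obtain
\begin{equation}\label{two}
\begin{aligned}
|m|&\les|r'-r''|\,N^{\frac32}(M_3'M_3'')^{\frac32}\prod_{j\ge1}M_j^{-1}\\
&\les|r'-r''|\,\frac{M_3'}{M_3}\,\frac{M_3''}{M_4}\,M_4^{\frac12}\prod_{j\ge5}M_j^{-1}.
\end{aligned}
\end{equation}
As $|r'|+|r''|\les N^{2s}$, this gives the first of the two bounds in \eqref{fluxsym}. It also gives the second one if $M_3''\les M_5$, because $M_5/M_4\le(N/M_4)\Theta$.

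Suppose finally that $M_3''\gg M_5$. Then each vertex contains exactly two of the first four external frequencies, and its other external frequencies are at most $M_5$. Hence $M_4',M_4''\le M_5$, and both vertices satisfy (N1). By \eqref{add} and Lemma \ref{lem_res},
\[
|r'-r''|=\frac{|W-r''\Omega|}{|\Omega'|}\les\frac{N^{2s+\frac52}\,\Theta}{M_4^{3/2}M_3'} .
\]
Inserting this in \eqref{two} gives the second bound in \eqref{fluxsym}. Lemma \ref{lem_flux} now yields $|\int_I\mathcal R\,dt|\les T\La^{2s}$, which completes the proof.
\end{proof}

\section{Estimate for the difference}\label{sec6}

\begin{prop}\label{prop_diff}
The solutions $z_1,z_2$ given by Proposition \ref{prop_long} for two data that satisfy \eqref{data} obey
\[
\sup_{t\in I}\|(1+|D|/\La)^\sigma(z_1-z_2)(t)\|_{L^2}\le C\|(1+|D|/\La)^\sigma(z_1-z_2)(0)\|_{L^2}.
\]
Moreover, two solutions of \eqref{eq1} in $C(J;H^{\frac32})$ that agree at one time agree on $J$.
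\end{prop}

\begin{proof}
The estimate follows from \eqref{duh} and the contraction property.

The system is invariant under time translations and under $(t,\eta,\psi)\mapsto(-t,\eta,-\psi)$. It therefore suffices to prove uniqueness on a short interval to the right of $0$. Let $Z$ be a solution, and take a chart at $Z(0)$. For small times, $z=Z-Z_0$ satisfies $\|z\|_{H^{-1/4}}\le\e_*$.

Let $\xi'$ and $\xi''$ be the two largest input frequencies in a term of $F$. Whether or not the output is among the first two factors, we have
\[
\LR{\xo}^3\mathfrak m_d\les\LR{\xi'}^{\frac32}\LR{\xi''}^{\frac32}\prod_{j\ge3}M_j^{-1}.
\]
By \eqref{fixed}, $F(z)$ is continuous in time with values in $H^{\frac12}$. Hence $\cD(\one_I(F(z)+f(z)))$ is $O(T^{\frac12})$ in $X^{\frac12,1}$, and so in $Y^{\frac12}$. For large $\La$, the function
\[
\chi(t)U(t)z(0)+\cD(\one_I(F(z)+f(z)))
\]
lies in the set \eqref{ball} with $\sigma=\frac12$ and coincides with $z$ on $I$. It is thus the unique fixed point of Proposition \ref{prop_long}.
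\end{proof}

\subsection{Proof of Theorem \ref{theo1}}

We only consider positive times. We apply Propositions \ref{prop_long} and \ref{prop_diff} in a chart at $Z(0)$. They give a unique maximal solution $Z\in C([0,t^*);H^s)$. They also give Lipschitz dependence for a short time, near each point of the trajectory. By compactness, this dependence extends to every $[0,t_1]\subset[0,t^*)$. The last proof shows that $Z\in C^1([0,t^*);H^{-1})$ and that the gradient of $E$ is continuous from $H^{\frac32}$ to $H^1$. Hence $E$ is conserved.

Assume that $t^*<\infty$. The energy bounds $\eta$ in $H^2$, so the surface is uniformly Lipschitz. Flattening the domain by $(x,y)\mapsto(x,y-\eta(x))$ then gives
\[
\||D|^{\frac12}\psi\|_{L^2}+\|G(\eta)\psi\|_{H^{-\frac12}}\le C(E)\|\nabla\Phi\|_{L^2}\le C(E)\sqrt{2E}.
\]
Since $\Phi$ is harmonic, we have the Rellich identity
\[
\mathcal B=\Big(\tfrac12\Phi_x^2-\tfrac12\Phi_y^2+\eta_x\Phi_x\Phi_y\Big)\Big|_{y=\eta}
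=\p_x\int_{-\infty}^{\eta}\Phi_x\Phi_y\,dy,
\]
so $\mathcal B$ is bounded in $H^{-2}$. Thus $Z$ is bounded in $L^2$ and $\p_tZ$ is bounded in $H^{-\frac52}$. It follows that $Z(t)$ converges in $H^{-\frac14}$, as $t\to t^*$, to some $Z_*\in L^2$.

Take a chart at $Z_*$ and put $z=Z-Z_0$. There is $t_0<t^*$ such that $\|z(t)\|_{H^{-1/4}}\le\e_*$ on $[t_0,t^*)$. Since $z$ is bounded in $L^2$, there is a single $K$ such that $z(t)$ satisfies \eqref{data}, with $\sigma=s$, whenever $t\in[t_0,t^*)$ and $\La\ge1+\|z(t)\|_{H^s}^{1/s}$. Let $\La_*\ge1$ be given by Proposition \ref{prop_long}, and define
\[
\La_k=\La_*+\|z(t_k)\|_{H^s}^{\frac1s},\qquad t_{k+1}=t_k+\La_k^{-\frac34}.
\]
By Propositions \ref{prop_long} and \ref{prop_diff} and the maximality of $t^*$, we have $t_k<t^*$ for every $k$. In particular $\La_k\to\infty$.

We sum the second estimate in \eqref{apri} over the intervals $[t_j,t_{j+1}]$ with $j<k$, use the first estimate at $t_0$ and $t_k$, and let $n\to\infty$. Since $\|z\|_{H^s}^2\sim\|z\|_{L^2}^2+\lim_n\mathcal Q_n(z)$, we obtain
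\[
\La_k^{2s}\les\La_0^{2s}+\La_k^{2s-\frac14}+\sum_{j<k}(t_{j+1}-t_j)\La_j^{2s}.
\]
The second term on the right is absorbed by Young's inequality. The discrete Gronwall lemma then gives, for some $C_1$ independent of $k$,
\begin{equation}\label{gron}
\La_k^{2s}\le C_1\La_0^{2s}e^{C_1(t_k-t_0)}.
\end{equation}
This contradicts $\La_k\to\infty$. Hence $t^*=\infty$. \qed

\medskip
Corollary \ref{cor1} follows by applying Theorem \ref{theo1} for every $s$ and using the equation for the time derivatives.

For Corollary \ref{cor2}, take a chart at $Z_*=0$. If $E$ is small enough, then $\|Z(t)\|_{L^2}\le\e_*/2$ for all $t$, so this one chart contains the whole trajectory. Then \eqref{gron} holds with $t_0=0$ and with $C_1$ depending only on $s$, and it forces $t_k\to\infty$. Between two consecutive times $t_k$, the $H^s$ norm is controlled by \eqref{ball}.

\end{document}
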